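\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the volumes of hyperbolic mapping tori of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare the hyperbolic volume of a pseudo-Anosov mapping torus with translation lengths in Teichm\"uller space. We show that, in every genus, the ratio of the volume to the $L^1$ translation length lies between $1/2$ and $1$. We deduce that Brock's lower bound for the volume in terms of the Weil--Petersson translation length holds with a constant independent of the genus. A concavity property of the Gauss equation for minimal surfaces also allows us to divide the upper bounds of Brock--Bromberg and Kojima--McShane by three.
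\end{abstract}

\maketitle
\tableofcontents

\section{Background and main result}

Estimates which do not depend on the topology are rare in Teichm\"uller theory. This note supplies one for the volumes of fibred hyperbolic $3$-manifolds.

Let $\Sigma$ be a closed, oriented surface of genus $g\geq2$, let $|\Sigma|:=4\pi(g-1)$ denote its hyperbolic area, and let $\T$ denote its Teichm\"uller space. For $X\in\T$, let $h$ denote the hyperbolic metric of $X$, and let $\Q(X)$ denote its space of holomorphic quadratic differentials. Tangent vectors at $X$ are represented by Beltrami differentials, and pair with $\Q(X)$ by $\langle\phi,\mu\rangle:=\Re\int\phi\mu\,dx\,dy$. If $h=e^{2\eta}|dz|^2$, we write $|\phi|_h:=e^{-2\eta}|\phi(z)|$, and we denote by $\|\phi\|_{L^p}$ the $L^p$ norm of this function with respect to hyperbolic area. For $p\in\{1,2,\infty\}$, with conjugate exponent $p'$, the formula
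\begin{equation}
\|\xi\|_p:=\max\big\{\langle\phi,\xi\rangle\ \big|\ \phi\in\Q(X),\ \|\phi\|_{L^{p'}}\leq1\big\}
\end{equation}
defines a Finsler metric over $\T$. Let $d_p$ denote its distance, so that $d_2$ is the Weil--Petersson distance and $d_\infty$ is the Teichm\"uller distance.

Let $\psi$ be a pseudo-Anosov mapping class, and define its {\sl translation lengths} by
\begin{equation*}
\tau_p(\psi):=\lim_{k\to\infty}\frac1k d_p(X,\psi^kX)\ .
\end{equation*}
Thus $\tau_2(\psi)$ is the length of the closed Weil--Petersson geodesic of $\psi$ (see \cite{DW03}), and $\tau_\infty(\psi)$ is the logarithm of its dilatation $\lambda(\psi)$. By Thurston's theorem, the mapping torus $M_\psi$ is hyperbolic. In \cite{Bro03}, Brock showed that there exist $a_g,b_g>0$ such that
\begin{equation}\label{eqn:Brock}
a_g\,\tau_2(\psi)\leq\Vol(M_\psi)\leq b_g\,\tau_2(\psi)\ .
\end{equation}
Lifting to a cover of $\Sigma$ of degree $d$ multiplies the volume by $d$ and $\tau_2$ by at most $\sqrt d$, so that $b_g$ must grow at least like $\sqrt g$. This leaves two questions which, to our knowledge, have remained open. Can $a_g$ be chosen independently of $g$? Is there another metric over $\T$ for which both constants are independent of $g$? We answer both in the affirmative.

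\begin{theorem}\label{intro:thm:WP}
There exists $a>0$ such that, for every $g\geq2$ and every pseudo-Anosov mapping class $\psi$ of the closed surface of genus $g$,
\begin{equation}
a\,\tau_2(\psi)\leq\Vol(M_\psi)\leq\sqrt{\pi(g-1)}\,\tau_2(\psi)\ .
\end{equation}
\end{theorem}

\begin{remark}
In \cite{BBB23}, Bridgeman--Brock--Bromberg obtain lower bounds of this type by means of renormalized volume, with a constant which tends to zero as the genus grows. In \cite{BB16}, building on work of Schlenker \cite{Sch13}, Brock--Bromberg prove the upper bound with $b_g=3\sqrt{\pi(g-1)}$.
\end{remark}

Theorem \ref{intro:thm:WP} will be derived from a sharper statement involving minimal surfaces. Let $\K(X)\subseteq\Q(X)$ denote the set of Hopf differentials of equivariant conformal minimal immersions of the universal cover of $X$ into $\mathbb H^3$. In \cite{BS23}, Bronstein--Smith prove that the almost fuchsian part of $\K(X)$ is convex, and note that it therefore defines a Finsler metric over $\T$. Their key observation is that a power of the conformal factor of the immersion is a concave function of the Hopf differential. We use this idea in the following form: written in terms of a suitable power of the conformal factor, the Gauss equation is itself concave. Computing
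\begin{equation}\label{eqn:KNorm}
\|\xi\|_\K:=\max\big\{\langle\phi,\xi\rangle\ \big|\ \phi\in\K(X)\big\}
\end{equation}
is then a problem of convex optimization, and we will see that its Lagrange multipliers assemble into a conformal structure over $M_\psi$ of controlled Yamabe constant. Let $d_\K$ and $\tau_\K$ denote the distance and the translation length of \eqref{eqn:KNorm}.

\begin{theorem}\label{intro:thm:main}
For every $g\geq2$ and every pseudo-Anosov mapping class $\psi$ of the closed surface of genus $g$,
\begin{equation}
\frac12\tau_1(\psi)\leq\Vol(M_\psi)\leq\tau_\K(\psi)\leq\tau_1(\psi)\ .
\end{equation}
\end{theorem}

\begin{remark}
The second inequality is proven in Theorem \ref{thm:upper}. The method of \cite{Sch13} would give $\frac32\tau_1(\psi)$ as an upper bound. The first inequality follows from Theorem \ref{thm:lower}, which concerns all quasi-fuchsian manifolds. Its strategy, which is to decrease the renormalized volume and to open any nodes encountered on the way, is that of \cite{BBB23}. What removes the dependence on the genus is the use of $d_1$ in place of $d_2$.
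\end{remark}

Our methods also apply to the comparison between entropy and volume studied by Kin--Kojima--Takasawa in \cite{KKT09}.

\begin{theorem}\label{intro:thm:entropy}
For every pseudo-Anosov mapping class $\psi$ of an oriented surface of finite type and of Euler characteristic $\chi<0$,
\begin{equation}
\Vol(M_\psi)\leq\pi|\chi|\log\lambda(\psi)\ .
\end{equation}
\end{theorem}

\begin{remark}
In \cite{KM18}, Kojima--McShane prove this with $3\pi$ in place of $\pi$. We do not determine the best constant, but the following numerical observation, which is not used below, indicates that little room remains. The torus bundle with monodromy $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ carries a hyperbolic metric with cone angle $4\pi/3$ along its zero section (see \cite{HPS01}). Its quotient by $-\mathrm{Id}$ is an orbifold finitely covered by closed mapping tori. For these, integration of Schl\"afli's formula gives $\Vol(M_\psi)\approx3.03\,|\chi|\log\lambda(\psi)$.
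\end{remark}

\section{Preliminaries}

We collect here the formulae and the known results on which our proofs depend. Unless otherwise stated, gradients, laplacians and integrals are taken with respect to $h$.

Given $\phi\in\Q(X)$ and a smooth function $w>0$, the tensors $w^2h$ and $\Re(\phi)$ are the fundamental forms of an equivariant minimal immersion into $\mathbb H^3$ if and only if they satisfy the Gauss equation
\begin{equation}\label{eqn:Gauss}
\Delta\log w=-1+w^2+w^{-2}|\phi|_h^2
\end{equation}
(see \cite{Uhl83}). Thus $\K(X)$ is the set of all $\phi$ for which \eqref{eqn:Gauss} has a solution.

By H\"older's inequality,
\begin{equation}\label{eqn:Holder}
\|\xi\|_1\leq|\Sigma|^{1/2}\|\xi\|_2\leq|\Sigma|\,\|\xi\|_\infty\ .
\end{equation}
Every tangent vector $\xi$ has a unique representative of the form $\bar q/h$, with $q\in\Q(X)$. The orthogonal projection of measurable quadratic differentials onto $\Q(X)$ has norm at most $3$ with respect to $L^\infty$ (see \cite[Chapter III]{Kra72}). Pairing $\xi$ with the projection of $q/|q|_h$, we obtain
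\begin{equation}\label{eqn:Bergman}
\|q\|_{L^1}\leq3\|\xi\|_1\ .
\end{equation}

By a {\sl cylinder of modulus $m$} in $X$, we mean an essential, conformally embedded copy of $\{0<\Im\zeta<m\}/\Z$. By Cauchy's estimates, a holomorphic function over a cylinder which is bounded by $1$ differs from its constant Fourier coefficient by $O(e^{-2\pi d})$, where $d$ is the euclidean distance to the boundary. For $\phi\in\Q(X)$, we denote by $b(\phi)$ the constant Fourier coefficient of $\phi/d\zeta^2$.

\begin{lemma}\label{lemma:cylinder}
Let $\xi$ be the tangent vector obtained by lengthening a cylinder of modulus $m$ at unit rate. For all $\phi\in\Q(X)$,
\begin{equation*}
\langle\phi,\xi\rangle=-\frac12\Re b(\phi)\ ,\quad|b(\phi)|\leq\frac{\pi^2}{m^2}\|\phi\|_{L^\infty}\ ,\quad\text{and}\quad|b(\phi)|\leq\frac{\sqrt2\pi}{m^{3/2}}\|\phi\|_{L^2}\ .
\end{equation*}
Furthermore, the geodesic homotopic to the core of the cylinder has length at most $\pi/m$.
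\end{lemma}

\begin{proof}
The vector $\xi$ is represented by the Beltrami differential equal to $-1/(2m)$ over the cylinder and to zero elsewhere, which gives the first relation. By the Schwarz lemma, $h\leq(\pi/m)^2\sin^{-2}(\pi\Im\zeta/m)|d\zeta|^2$. The second relation and the length bound follow upon integrating over the middle circle. Integrating over the whole cylinder gives $\|\phi\|_{L^2}^2\geq|b(\phi)|^2m^3/(2\pi^2)$.
\end{proof}

Our upper bound rests on the following consequence of Perelman's work (see \cite{KL08,AST07}). Its use for estimating hyperbolic volumes goes back to Agol--Storm--Thurston \cite{AST07}.

\begin{theorem}[Perelman]\label{thm:Perelman}
Let $M$ be a closed hyperbolic $3$-manifold. Every riemannian metric over $M$ of scalar curvature at least $-6$ has volume at least $\Vol(M)$.
\end{theorem}

For the lower bound, given $X,Y\in\T$, consider the quasi-fuchsian group whose two domains of discontinuity uniformize $X$ and the mirror image of $Y$. Let $\Omega$ denote the first of these domains, and let $S(X,Y)\in\Q(X)$ denote the Schwarzian derivative of the Riemann map $\D\to\Omega$.

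\begin{theorem}[Kraus--Nehari, Ahlfors--Weill \cite{AW62}]\label{thm:AW}
For all $X,Y\in\T$, $\|S(X,Y)\|_{L^\infty}\leq3/2$. If $\|S(X,Y)\|_{L^\infty}\leq r<1/2$, then $d_\infty(X,Y)\leq\operatorname{artanh}(2r)$.
\end{theorem}

Let $V(X,Y)$ denote the renormalized volume of the corresponding quasi-fuchsian manifold, normalized as in \cite{BBB19}. We refer to \cite{KS08,BBB19} for the first of the following properties, and to \cite{Sch13,BB16,KM18} for the second.

\begin{theorem}[Renormalized volume]\label{thm:RenVol}
The function $V$ has the following properties.
\begin{enumerate}
\item It is smooth and non-negative, and the differential of $V(\cdot,Y)$ at $X$ is $\langle S(X,Y),\cdot\rangle$.
\item If $\psi$ is pseudo-Anosov, then $V(\psi^kY,\psi^{-k}Y)/(2k)$ tends to $\Vol(M_\psi)$ as $k\to\infty$.
\end{enumerate}
\end{theorem}

We will also use Bers' theorem \cite{Ber70} that, for fixed $Y$, every sequence of these quasi-fuchsian representations subconverges, after conjugation, to a discrete and faithful representation. Likewise, we will use Masur's theorem \cite{Mas76,Wol03} that the completion of $(\T,d_2)$ is the augmented Teichm\"uller space $\overline\T$, obtained by adding to $\T$ the marked noded surfaces. The last tool is the following (see \cite{Eke74}).

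\begin{theorem}[Ekeland's variational principle]\label{thm:Ekeland}
Let $U$ be a continuous function, bounded below, over a complete metric space. For every point $X$ and every $r>0$, there exists a point $Z$ such that $U(Z)+r\,d(X,Z)\leq U(X)$ and, for all $Z'$, $U(Z')\geq U(Z)-r\,d(Z,Z')$.
\end{theorem}

\section{Stable conformal minimal immersions}

Fix $X\in\T$. For positive $w\in C^{2,\alpha}(X)$ and $\phi\in\Q(X)$, define
\begin{equation}\label{eqn:G}
\G(w,\phi):=\Delta w-\frac{|\nabla w|^2}{w}+w-w^3-\frac{|\phi|_h^2}{w}\ .
\end{equation}
The zeroes of $\G$ are precisely the solutions of \eqref{eqn:Gauss}, and they are smooth. The function $(x,y)\mapsto|x|^2/y$ is convex for $y>0$, so that {\sl at every point of $X$, $\G$ is a concave function of the pair $(w,\phi)$}.

The {\sl Jacobi operator} of a solution $(w,\phi)$ is
\begin{equation*}
J:=-\Delta+2\big(w^2-w^{-2}|\phi|_h^2\big)\ .
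\end{equation*}
The derivative of $\G$ at this solution is
\begin{equation*}
D\G(\dot w,\dot\phi)=-wJ(\dot w/w)-2w^{-1}(\phi,\dot\phi)_h\ ,
\end{equation*}
where $(\cdot,\cdot)_h$ is the real inner product of the norm $|\cdot|_h$. We call the solution {\sl stable}, {\sl strictly stable} or {\sl critical} according to whether the least eigenvalue of $J$ is non-negative, positive or zero. In the critical case, $\phi\neq0$, and the kernel of $J$ is spanned by a positive function $f$. We then call
\begin{equation}\label{eqn:multipliers}
n:=\frac fw\quad\text{and}\quad\mu:=\frac{n\bar\phi}{wh}
\end{equation}
the {\sl multipliers} of the solution. They are defined up to a common positive factor. They satisfy $\langle\phi,\mu\rangle>0$ and, since $J$ is self-adjoint,
\begin{equation}\label{eqn:adjoint}
\int n\,D\G(\dot w,\dot\phi)=-2\langle\dot\phi,\mu\rangle\ .
\end{equation}

We begin by estimating the size of $\K(X)$.

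\begin{lemma}\label{lemma:bounds}
For all $\phi\in\K(X)$, $\|\phi\|_{L^2}\leq\frac12|\Sigma|^{1/2}$ and $\|\phi\|_{L^\infty}<1$.
\end{lemma}

\begin{proof}
Let $w$ solve \eqref{eqn:Gauss}, so that
\begin{equation}\label{eqn:phiSquared}
|\phi|_h^2=w^2(1+\Delta\log w)-w^4\ .
\end{equation}
Integrating yields $\int|\phi|_h^2=\int(w^2-w^4-2|\nabla w|^2)\leq|\Sigma|/4$, which is the first estimate.

For the second, lift to the Poincar\'e disk, placing any given point at the origin. The function $s:=1-|z|^2$ satisfies
\begin{equation*}
\Delta s=-s^2\ ,\quad|\nabla s|^2=s^2(1-s)\ ,\quad\text{and}\quad\Delta\log s=-1\ .
\end{equation*}
Set $N:=s^2e^{3s}$, $\kappa:=se^{s/2}$ and $\theta:=N^{1/2}w$. The gradients of $\log\theta$ and $\log\kappa$ are bounded, $\theta^2=O(s^2)$, and the level circles of $s$ have length $O(1/s)$. We may therefore integrate by parts over $\D$ to obtain
\begin{equation*}
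\int\theta^2\Delta\log\theta=-2\int|\nabla\theta|^2=2\int\theta^2\frac{\Delta\kappa}{\kappa}-2\int\kappa^2|\nabla(\theta/\kappa)|^2\leq2\int\theta^2\frac{\Delta\kappa}{\kappa}\ .
\end{equation*}
Multiplying \eqref{eqn:phiSquared} by $N$ and integrating, we deduce that
\begin{equation*}
\int N|\phi|_h^2\leq\int N(Qw^2-w^4)\leq\frac14\int NQ^2\ ,
\end{equation*}
where
\begin{equation*}
Q:=1+2\frac{\Delta\kappa}{\kappa}-\frac12\Delta\log N=2-s^2-\frac12s^3\ .
\end{equation*}
Since $\phi$ is holomorphic, the mean of $|\phi|_h^2$ over each level circle of $s$ is at least $s^4|\phi|_h^2(0)$. Since $s$ pushes the hyperbolic area forward to $4\pi s^{-2}ds$, it follows that
\begin{equation*}
|\phi|_h^2(0)\int_0^14s^4e^{3s}\,ds\leq\int_0^1Q^2e^{3s}\,ds\ .
\end{equation*}
Finally,
\begin{equation*}
\int_0^1(4s^4-Q^2)e^{3s}\,ds=\frac{784-25e^3}{972}>0\ ,
\end{equation*}
so that $|\phi|_h(0)<1$.
\end{proof}

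The next lemma uses the test function argument of Crandall--Rabinowitz \cite{CR75}.

\begin{lemma}\label{lemma:compactness}
The set of stable solutions is compact in the $C^\infty$ topology.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:bounds}, $\phi$ is bounded and, by the maximum principle, $w\leq1$. Multiplying \eqref{eqn:Gauss} by $w^{-2}$ and integrating gives
\begin{equation*}
\int w^{-4}|\phi|_h^2=2\int|\nabla w^{-1}|^2+\int w^{-2}-|\Sigma|\ .
\end{equation*}
The inequality $\int w^{-1}J(w^{-1})\geq0$ thus becomes
\begin{equation*}
3\int|\nabla w^{-1}|^2+2\int w^{-2}\leq4|\Sigma|\ .
\end{equation*}
By the Sobolev embedding theorem, $w^{-1}$ is bounded in $L^p$ for every finite $p$. The same then holds for $\log w$ and $\Delta\log w$, and the result follows by elliptic regularity.
\end{proof}

We now combine concavity with Uhlenbeck's continuation along rays \cite{Uhl83}.

\begin{lemma}\label{lemma:body}
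If $\G(w,\phi)\geq0$ for some $w$, then $\phi$ is the Hopf differential of a stable solution. Consequently, $\K(X)$ is a compact, convex, symmetric neighbourhood of the origin, and \eqref{eqn:KNorm} defines a continuous Finsler metric over $\T$.
\end{lemma}

\begin{proof}
Since $(1,0)$ is a strictly stable solution, we may suppose that $\phi\neq0$. Let $t_0$ be the supremum of those $t$ such that $t'\phi$ admits a strictly stable solution for all $t'\in[0,t]$. It is positive by the implicit function theorem, and finite by Lemma \ref{lemma:bounds}. By Lemma \ref{lemma:compactness}, there exists a stable solution $(w_0,t_0\phi)$. This solution is critical, for otherwise it could be continued beyond $t_0$. Let $(n,\mu)$ be its multipliers. By concavity and \eqref{eqn:adjoint},
\begin{equation*}
0\leq\int n\,\G(w,\phi)\leq\int n\,D\G(w-w_0,\phi-t_0\phi)=2(t_0-1)\langle\phi,\mu\rangle\ .
\end{equation*}
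Thus $t_0\geq1$, and the first assertion follows.

The set $\K(X)$ is therefore the projection both of the convex set $\{\G\geq0\}$ and of the compact set of stable solutions. It is symmetric, and it is a neighbourhood of the origin because $\G(1/2,0)>0$. The estimates of Lemma \ref{lemma:compactness} are locally uniform in $X$, so that $\|\cdot\|_\K$ is upper semicontinuous. If $\G(w,\phi)=0$ and $0<t<1$ then, by concavity, $\G(tw+(1-t)/2,t\phi)>0$. This condition persists under perturbations of $X$ and $\phi$, so that $\|\cdot\|_\K$ is also lower semicontinuous.
\end{proof}

\begin{lemma}\label{lemma:multipliers}
For every non-zero tangent vector $\xi$ at $X$, there exists a critical solution $(w_0,\phi_0)$, with multipliers $(n,\mu)$, such that $\mu$ represents $\xi$ and
\begin{equation}\label{eqn:value}
\int nw_0^3=\|\xi\|_\K\ .
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi_0$ maximize $\langle\cdot,\xi\rangle$ over $\K(X)$, and let $(w_0,\phi_0)$ be a stable solution. Since $\phi_0$ is not an interior point of $\K(X)$, this solution is critical. The image of $D\G(\cdot,0)$ consists of the functions orthogonal to $n$. It follows by \eqref{eqn:adjoint} that $D\G$ is surjective. Near $(w_0,\phi_0)$, the zero set of $\G$ is thus a submanifold, and its tangent space projects onto the kernel of $\langle\cdot,\mu\rangle$. By maximality, $\langle\cdot,\xi\rangle$ vanishes over this kernel. Since both forms are positive at $\phi_0$, we may rescale the multipliers so that $\mu$ represents $\xi$. Finally, integrating the equation $Jf=0$ yields
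\begin{equation*}
\int nw_0^3=\int fw_0^2=\int fw_0^{-2}|\phi_0|_h^2=\langle\phi_0,\mu\rangle=\|\xi\|_\K\ .\qedhere
\end{equation*}
\end{proof}

\section{Proofs of main results}

The theorems of the introduction will follow from the next three estimates.

\begin{theorem}\label{thm:upper}
For every pseudo-Anosov $\psi$ and every $X\in\T$, $\Vol(M_\psi)\leq d_\K(X,\psi X)$.
\end{theorem}

\begin{theorem}\label{thm:comparison}
For all $0<\eps\leq1/10$, there exists $C(\eps)>0$, independent of the genus, such that, for all $X,Y\in\T$,
\begin{equation}
d_2(X,Y)\leq C(\eps)\,d_1(X,Y)+27g\sqrt\eps\ .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:lower}
For all $0<r<1/2$, and for all $X,Y\in\T$,
\begin{equation}
V(X,Y)\geq r\big(d_1(X,Y)-|\Sigma|\operatorname{artanh}(2r)\big)\ .
\end{equation}
\end{theorem}

For the first of these, we study the problem dual to \eqref{eqn:KNorm}. Given a smooth function $n>0$ and a smooth Beltrami differential $\mu$ over $X$, define
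\begin{equation}\label{eqn:E}
E(n,\mu):=\sup_{w>0}\int\bigg(n\,\G(w,0)+\frac{|\mu|^2}{n}w\bigg)\ .
\end{equation}
Being a supremum of convex functions, $E$ is a convex function of $(n,\mu)$. Given also a smooth vector field $P$, define
\begin{equation*}
B:=\Delta n+2\operatorname{div}(nP)+n|P|^2+n+\frac{|\mu|^2}{n}\quad\text{and}\quad\hat E(n,\mu,P):=2\int n^{-1/2}(B_+/3)^{3/2}\ ,
\end{equation*}
where $B_+:=\max(B,0)$.

\begin{lemma}\label{lemma:duality}
For all $(n,\mu,P)$, $E(n,\mu)\leq\hat E(n,\mu,P)$. Furthermore, for every tangent vector $\xi$ and every $\delta>0$, there exists $(n,\mu,P)$ such that $\mu$ represents $\xi$ and
\begin{equation*}
\hat E(n,\mu,P)<2\|\xi\|_\K+\delta\ .
\end{equation*}
\end{lemma}

\begin{proof}
Since $-|\nabla w|^2/w\leq-2\,dw(P)+|P|^2w$, the integral in \eqref{eqn:E} is at most $\int(Bw-nw^3)$. The first assertion follows upon maximizing this integrand pointwise in $w$.

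If $\xi=0$, we take $\mu=0$, $P=0$, and $n$ a small constant. Otherwise, we take the multipliers given by Lemma \ref{lemma:multipliers}, and we set $P:=\nabla\log w_0$. Since $n=f/w_0$,
\begin{equation*}
\Delta n+2\operatorname{div}(nP)+n|P|^2=n\bigg(\frac{\Delta f}{f}+\Delta\log w_0\bigg)\ .
\end{equation*}
Since $|\mu|^2/n=nw_0^{-2}|\phi_0|_h^2$, the equations $Jf=0$ and \eqref{eqn:Gauss} yield $B=3nw_0^2$. By \eqref{eqn:value}, $\hat E=2\int nw_0^3=2\|\xi\|_\K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $(X_t)_{t\in[0,1]}$ be a smooth path from $X$ to $\psi X$, parametrized so as to be constant near its end-points. Pulling back the universal curve and gluing by $\psi$, we obtain a fibration $t:M_\psi\to\R/\Z$ whose fibres are the surfaces $X_t$, with their hyperbolic metrics $h_t$.

Let $T$ be a vector field such that $dt(T)=1$. Its flow deforms the conformal structure of each fibre by an infinitesimal Beltrami differential $\mu_T$, which represents $\dot X_t$. Adding to $T$ a field $W$ tangent to the fibres adds $\bar\partial W$ to $\mu_T$. Over any given fibre, every smooth representative of $\dot X_t$ therefore arises in this manner.

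Choose $\delta>0$. We claim that $T$ and a smooth function $n>0$ may be chosen over $M_\psi$ such that, for all $t$,
\begin{equation}\label{eqn:fibrewise}
E(n,\mu_T)<2\|\dot X_t\|_\K+\delta\ .
\end{equation}
Over any given fibre, take the data furnished by Lemma \ref{lemma:duality}, and extend $n$, $T$ and $P$ smoothly. Since $\hat E$ and $\|\dot X_t\|_\K$ are continuous in $t$, \eqref{eqn:fibrewise} holds over all nearby fibres. Since $E$ is convex and $\mu_T$ is affine in $T$, the claim follows upon combining these local choices by a partition of unity of $\R/\Z$.

Consider the metric $h_t+n^2dt^2$, for which $T$ is orthogonal to the fibres. By Theorem \ref{thm:Perelman} and rescaling, $M_\psi$ carries no metric of non-negative scalar curvature. The solution of the Yamabe problem thus provides a function $w>0$ such that $G:=w^2(h_t+n^2dt^2)$ has scalar curvature $-6$.

Let $\nu$, $A$ and $K$ denote the unit normal, the shape operator and the intrinsic curvature of the fibres with respect to $G$. Gauss' equation and Bochner's formula give
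\begin{equation*}
-3=K-\det A+\operatorname{Ric}(\nu,\nu)\quad\text{and}\quad\int\operatorname{Ric}(\nu,\nu)\,d\!\Vol_G=2\int\det A\,d\!\Vol_G\ ,
\end{equation*}
so that
\begin{equation*}
2\Vol(G)=\int(-K-1-\det A)\,d\!\Vol_G\ .
\end{equation*}
The volume form of $G$ is $nw^3dt$ times the area form of $h_t$, and $-K=w^{-2}(1+\Delta\log w)$. The trace-free part of $A$ has eigenvalues $\pm|\mu_T|/(nw)$, so that $-\det A\leq|\mu_T|^2/(nw)^2$. It follows by Theorem \ref{thm:Perelman} and \eqref{eqn:fibrewise} that
\begin{equation*}
2\Vol(M_\psi)\leq2\Vol(G)\leq\int_0^1\int_{X_t}\bigg(n\,\G(w,0)+\frac{|\mu_T|^2}{n}w\bigg)dt\leq2\int_0^1\|\dot X_t\|_\K\,dt+\delta\ .
\end{equation*}
Since $\delta$ and the path are arbitrary, the result follows.
\end{proof}

The ratio $\|\xi\|_2/\|\xi\|_1$ is unbounded over surfaces with short geodesics. To compare $d_2$ with $d_1$, we make these geodesics shorter still.

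\begin{proof}[Proof of Theorem \ref{thm:comparison}]
In this proof, $C$ denotes constants depending only on $\eps$. Choose a smooth function $\sigma(\ell)\geq0$, equal to $\ell^{-2}$ for $\ell\leq\eps/2$ and to zero for $\ell\geq\eps$. Given $X\in\T$, let $\Gamma$ denote its set of simple closed geodesics of length less than $\eps$. These are disjoint, and there are at most $3g-3$ of them. Let $\hat X$ be the surface obtained by cutting $X$ along each $\gamma\in\Gamma$ and inserting, without twisting, a flat cylinder of modulus $\sigma(\ell_\gamma)$, where $\ell_\gamma$ is the length of $\gamma$. The same surface is obtained by stretching a collar of each $\gamma$, so that $X\mapsto\hat X$ is smooth.

By the collar lemma, the elements of $\Gamma$ have disjoint collars of the form
\begin{equation*}
\big\{|\ell_\gamma\Im\zeta|<\arccos(\ell_\gamma)\big\}/\Z\ ,\qquad h=\frac{\ell_\gamma^2\,|d\zeta|^2}{\cos^2(\ell_\gamma\Im\zeta)}\ .
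\end{equation*}
Each contains the $2$-neighbourhood of its core, and outside these collars the injectivity radius is at least $\eps/2$. The collar of $\gamma$ and the inserted cylinder together form a cylinder $\mathcal C_\gamma\subseteq\hat X$ of modulus
\begin{equation}\label{eqn:modulus}
m_\gamma\geq\ell_\gamma^{-1}+\sigma(\ell_\gamma)\geq C^{-1}\ell_\gamma^{-2}\ .
\end{equation}
Inserting the cylinders gradually, one after the other, we obtain from Lemma \ref{lemma:cylinder}
\begin{equation*}
d_2(X,\hat X)\leq\sum_{\gamma\in\Gamma}\int_{1/\ell_\gamma}^\infty\frac{\pi}{\sqrt2}m^{-3/2}\,dm\leq(3g-3)\sqrt2\pi\sqrt\eps\leq\frac{27}{2}g\sqrt\eps\ .
\end{equation*}
It thus suffices to show that, if $\hat\xi$ is the image of a tangent vector $\xi$ under $X\mapsto\hat X$, and if $\phi\in\Q(\hat X)$ satisfies $\|\phi\|_{L^2}\leq1$, then
\begin{equation}\label{eqn:Lipschitz}
\langle\phi,\hat\xi\rangle\leq C\|\xi\|_1\ .
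\end{equation}

We first estimate $\phi$. By Lemma \ref{lemma:cylinder} and \eqref{eqn:modulus}, its constant coefficient $b_\gamma$ in $\mathcal C_\gamma$ satisfies
\begin{equation}\label{eqn:bgamma}
|b_\gamma|\leq C\ell_\gamma^3\ .
\end{equation}
View $X\setminus\Gamma$ as a subset of $\hat X$, still furnished with the metric $h$ of $X$. Every point outside the collars is the centre of an embedded disk of radius $\eps/2$ in $X\setminus\Gamma$. By the Schwarz lemma, the hyperbolic metric of $\hat X$ is at most $Ch$ over the concentric disk of half this radius. The mean value inequality then gives $|\phi|_h\leq C$ at the centre. In particular, $|\phi/d\zeta^2|\leq C$ along $\partial\mathcal C_\gamma$, so that $|\phi/d\zeta^2-b_\gamma|\leq Ce^{-2\pi d}$ at euclidean distance $d$ from this boundary. Over the collar, $\cos(\ell_\gamma\Im\zeta)/\ell_\gamma\leq\min(\ell_\gamma^{-1},1+d)$, and so $|\phi|_h\leq|b_\gamma|\ell_\gamma^{-2}+C(1+d)^2e^{-2\pi d}$. Hence
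\begin{equation}\label{eqn:phibounded}
|\phi|_h\leq C\quad\text{over }X\setminus\Gamma\ .
\end{equation}

We next choose a representative of $\xi$ adapted to $\Gamma$. Let $\bar q/h$ be its harmonic representative, and let $(h_t)$ be a family of hyperbolic metrics with $h_0=h$ and $\dot h_0=2\Re(q)$. Let $N_\gamma$ denote the $1$-neighbourhood of $\gamma$, and let $I_\gamma$ denote the integral of $|q|_h$ over $N_\gamma$. By \eqref{eqn:Bergman},
\begin{equation}\label{eqn:sum}
\sum_{\gamma\in\Gamma}I_\gamma\leq\|q\|_{L^1}\leq3\|\xi\|_1\ .
\end{equation}
A unit disk in the universal cover, centred on a lift of $\gamma$, projects into $N_\gamma$ with multiplicity at most $C/\ell_\gamma$. By Cauchy's estimates, $|q|_h+|\nabla q|_h\leq CI_\gamma/\ell_\gamma$ along $\gamma$. In particular,
\begin{equation}\label{eqn:dl}
|d\ell_\gamma(\xi)|\leq CI_\gamma\ .
\end{equation}
Let $\gamma_t:\R/\Z\to\Sigma$ be the constant speed $h_t$-geodesic homotopic to $\gamma$, and let $W$ be its variation field at $t=0$. We choose the parametrizations so that the tangential component $W^\top$ has mean zero. By the linearized geodesic equation, $(W^\top)''$ and $(W^\perp)''-W^\perp$ are bounded by $C|\nabla q|_h$, where derivatives are taken with respect to arc length. The maximum principle bounds $W^\perp$ and, upon integrating, we obtain $|W|+|W'|\leq CI_\gamma/\ell_\gamma$. Using Fermi coordinates and a cut-off function, extend $W$ to a field supported in $N_\gamma$ such that $|\nabla W|\leq CI_\gamma/\ell_\gamma$.

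Now pull $h_t$ back through an isotopy which has initial velocity $W$ and which sends each $\gamma$ to $\gamma_t$. Every element of $\Gamma$ is then a constant speed geodesic for all $t$, and $\xi$ is represented by $\mu:=\bar q/h+\bar\partial W$. Since $N_\gamma$ has area $2\sinh(1)\ell_\gamma$, \eqref{eqn:sum} yields $\int|\mu|\leq C\|\xi\|_1$.

With this choice, the maps by which the cylinders are glued do not depend on $t$. The vector $\hat\xi$ is therefore the sum of the class of $\mu$, extended by zero over the inserted cylinders, and of the vectors which lengthen each $\mathcal C_\gamma$ at the rate $\sigma'(\ell_\gamma)d\ell_\gamma(\xi)$. Consequently,
\begin{equation*}
\langle\phi,\hat\xi\rangle\leq\int_{X\setminus\Gamma}|\phi|_h|\mu|+\frac12\sum_{\gamma\in\Gamma}|b_\gamma|\,|\sigma'(\ell_\gamma)|\,|d\ell_\gamma(\xi)|\ .
\end{equation*}
Since $|\sigma'(\ell)|\leq C\ell^{-3}$, \eqref{eqn:Lipschitz} now follows from \eqref{eqn:bgamma}--\eqref{eqn:dl}.
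\end{proof}

By \eqref{eqn:Holder} and Theorem \ref{thm:comparison}, in which $\eps$ is arbitrarily small, the identity between $(\T,d_1)$ and $(\T,d_2)$ is uniformly continuous in both directions. The completion of $(\T,d_1)$ is thus also $\overline\T$. Fix $Y\in\T$. By Theorems \ref{thm:AW} and \ref{thm:RenVol}, the function $V_Y:=V(\cdot,Y)$ is Lipschitz with respect to $d_1$, and so extends continuously to $\overline\T$. We will show that it decreases at a definite rate when nodes are opened. We denote the Schwarzian derivative of $F$ by $\{F,\zeta\}$.

\begin{lemma}\label{lemma:univalent}
Let $F$ be univalent over $\{0<\Im\zeta<m\}$, and suppose that $F(\zeta+1)=F(\zeta)+1$. If $m$ is sufficiently large then, at distance $d\geq1$ from the boundary, $F'-1$ and $\{F,\zeta\}$ are $O(e^{-2\pi d})$, with universal constants.
\end{lemma}

\begin{proof}
The function $F''/F'$ is periodic and, by Koebe's theorem, is bounded by $4/d$. Its constant Fourier coefficient lies in $2\pi i\Z$, and therefore vanishes. It follows that $F''/F'$ and its derivative are $O(e^{-2\pi d})$. This gives the estimate for $\{F,\zeta\}$, and shows that $\log F'=c+O(e^{-2\pi d})$ for some constant $c$. Since $F'$ has mean $1$ over the middle circle, $e^c=1+O(e^{-\pi m})$.
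\end{proof}

\begin{lemma}\label{lemma:nodes}
For all $Z\in\overline\T\setminus\T$, there exists $Z'\in\T$ such that $V_Y(Z')\leq V_Y(Z)-d_1(Z,Z')$.
\end{lemma}

\begin{remark}
The relation between complex length and the Schwarzian derivative in a thin collar, which appears in \eqref{eqn:bS} below, also underlies the work \cite{BBV23} of Bridgeman--Bromberg--Vargas Pallete.
\end{remark}

\begin{proof}
Let $k$ be the number of nodes of $Z$. About each node, choose coordinates $x$ and $x'$ for the two branches, defined over disjoint neighbourhoods of closed unit disks. For $m>0$, let $Z_m$ be obtained by replacing each such pair of disks with the cylinder $\{xx'=e^{-2\pi m}\}$. We write $x=e^{2\pi i\zeta}$, so that this cylinder is $\{0<\Im\zeta<m\}/\Z$. With a continuous choice of markings, $(Z_m)$ is a path in $\T$ converging to $Z$, whose velocity $\dot Z_m$ lengthens each of the $k$ cylinders at unit rate.

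Let $\rho_m$ be the quasi-fuchsian representation of $(Z_m,Y)$, and let $\Omega_m$ be the domain which covers $Z_m$. Fix one of the cylinders, with core $\gamma\in\pi_1(\Sigma)$. It lifts to a univalent map $z_m$ from the strip $\{0<\Im\zeta<m\}$ into $\Omega_m$, such that $z_m(\zeta+1)=\rho_m(\gamma)z_m(\zeta)$. In a M\"obius coordinate sending the repelling and attracting fixed points of $\rho_m(\gamma)$ to $0$ and $\infty$, this map takes the form $e^{LF}$, where $\Re L>0$ and $F$ is as in Lemma \ref{lemma:univalent}. Denote $\omega:=2\pi i/L$. Since $F$ embeds the cylinder in the torus $\C/(\Z+\omega\Z)$, the length-area inequality gives
\begin{equation}\label{eqn:omega}
\Im\omega\geq m\ .
\end{equation}
In particular, $L$ tends to zero as $m\to\infty$.

We claim that $\omega-im$ remains bounded as $m\to\infty$. It suffices to show that every sequence of values of $m$ tending to infinity has a subsequence along which this holds. By Bers' theorem, we may suppose that $\rho_m$ converges to a discrete and faithful representation $\rho_\infty$. Since $\rho_\infty(\gamma)$ is then parabolic, after conjugating by a convergent sequence we may also suppose that $\rho_m(\gamma)z=e^Lz+1$. We then take
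\begin{equation}\label{eqn:F}
e^{LF}=1+(e^L-1)z_m\ .
\end{equation}

Let $p_m$ denote either $z_m(i)$ or $z_m(i(m-1))$. We show that $(p_m)$ is bounded in $\C$. The point $p_m$ lies above a point of $Z$ which does not depend on $m$, namely $x=e^{-2\pi}$ or $x'=e^{-2\pi}$. Each component of the complement of the nodes of $Z$ has non-abelian fundamental group. Some fixed loop at this point therefore represents an element $\beta$ which does not commute with $\gamma$. A fixed neighbourhood of this loop embeds conformally in $Z_m$ for all large $m$. By the Schwarz lemma, the hyperbolic distance in $\Omega_m$ from $p_m$ to $\rho_m(\beta)p_m$ is thus bounded.

Since $\rho_\infty$ is discrete and faithful, $\rho_\infty(\beta)$ does not fix $\infty$. The points $\infty$, $\rho_m(\beta)\infty$ and $\rho_m(\gamma\beta)\infty$ lie outside $\Omega_m$ and converge to three distinct limits. By Montel's theorem, Riemann maps $\D\to\Omega_m$ sending $0$ to $p_m$ form a normal family. If a subsequence of $(p_m)$ tended to $\infty$ then, by Hurwitz' theorem, the corresponding maps would tend locally uniformly to $\infty$. The same would then hold for $\rho_m(\beta)p_m$, and $\rho_\infty(\beta)$ would fix $\infty$. Thus $(p_m)$ is bounded.

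It follows by \eqref{eqn:F} that $F(i)$ and $F(i(m-1))$ both lie at bounded distance from $\omega\Z$. By Lemma \ref{lemma:univalent}, their difference is $im+O(1)$. Hence $im=j\omega+O(1)$ for some integer $j$ and, by \eqref{eqn:omega}, $j=1$ for large $m$. This proves the claim, and so
\begin{equation*}
L=\frac{2\pi}{m}+O(m^{-2})\ .
\end{equation*}

The lift of the cylinder to the fuchsian uniformization of $Z_m$ likewise takes the form $e^{\ell F_0}$, where $\ell\leq\pi/m$ is the length of $\gamma$ in $Z_m$ and $F_0$ is as in Lemma \ref{lemma:univalent}. By the chain rule, over the cylinder,
\begin{equation*}
S(Z_m,Y)=\Big(\{F,\zeta\}-\tfrac12L^2(F')^2-\{F_0,\zeta\}+\tfrac12\ell^2(F_0')^2\Big)d\zeta^2\ .
\end{equation*}
Evaluating along the middle circle, we obtain
\begin{equation}\label{eqn:bS}
b(S(Z_m,Y))=\tfrac12(\ell^2-L^2)+O(e^{-\pi m})\ .
\end{equation}
Summing over the $k$ cylinders, Theorem \ref{thm:RenVol} and Lemma \ref{lemma:cylinder} now yield
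\begin{equation*}
\frac{d}{dm}V_Y(Z_m)\geq\frac{3k\pi^2}{4m^2}+O(m^{-3})\quad\text{and}\quad\|\dot Z_m\|_1\leq\frac{k\pi^2}{2m^2}\ .
\end{equation*}
The first quantity thus exceeds the second for all $m$ greater than some $m_0$. Integrating over $[m_0,\infty)$ gives the result with $Z':=Z_{m_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Apply Theorem \ref{thm:Ekeland} to $V_Y$ over $(\overline\T,d_1)$, and let $Z$ be the resulting point. Since $V_Y\geq0$,
\begin{equation*}
r\,d_1(X,Z)\leq V(X,Y)\ .
\end{equation*}
Since $r<1$, Lemma \ref{lemma:nodes} shows that $Z\in\T$. Differentiating the second inequality of Theorem \ref{thm:Ekeland} at $Z$, we obtain $|\langle S(Z,Y),\xi\rangle|\leq r\|\xi\|_1$ for every tangent vector $\xi$. By duality, $\|S(Z,Y)\|_{L^\infty}\leq r$. Theorem \ref{thm:AW} and \eqref{eqn:Holder} then give
\begin{equation*}
d_1(Z,Y)\leq|\Sigma|\operatorname{artanh}(2r)\ ,
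\end{equation*}
and we conclude by the triangle inequality.
\end{proof}

We can now deduce the statements of the introduction.

\begin{proof}[Proof of Theorem \ref{intro:thm:main}]
Apply Theorem \ref{thm:lower} to the pair $(\psi^kY,\psi^{-k}Y)$, divide by $2k$, and let $k$ tend to infinity. By Theorem \ref{thm:RenVol}, $\Vol(M_\psi)\geq r\,\tau_1(\psi)$ for all $r<1/2$, and the first inequality follows. Since $M_{\psi^k}$ covers $M_\psi$ with degree $k$, Theorem \ref{thm:upper} gives $k\Vol(M_\psi)\leq d_\K(X,\psi^kX)$, and the second follows. The third holds because, by Lemma \ref{lemma:bounds}, $\|\cdot\|_\K\leq\|\cdot\|_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:thm:WP}]
The additive term of Theorem \ref{thm:comparison} does not affect translation lengths, so that $\tau_2\leq C(1/10)\,\tau_1$. By Lemma \ref{lemma:bounds}, $\tau_\K\leq\frac12|\Sigma|^{1/2}\tau_2=\sqrt{\pi(g-1)}\,\tau_2$. Both inequalities now follow from Theorem \ref{intro:thm:main}, with $a:=1/(2C(1/10))$.
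\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:thm:entropy}]
When the surface is closed, Theorem \ref{intro:thm:WP} and \eqref{eqn:Holder} give
\begin{equation*}
\Vol(M_\psi)\leq\tfrac12|\Sigma|\,\tau_\infty(\psi)=\pi|\chi|\log\lambda(\psi)\ .
\end{equation*}
Otherwise, let $O_j$ be the orbifold obtained by replacing every puncture with a cone point of order $j$, and let $M_j$ be the mapping torus of $\psi$ over $O_j$. For large $j$, $\chi\leq\chi(O_j)<0$. By Thurston's Dehn filling theorem, $M_j$ is a hyperbolic orbifold for large $j$, and its volume tends to $\Vol(M_\psi)$. Choose a characteristic cover of $O_j$ by a closed surface, of degree $d$, say. The map $\psi$ lifts to a pseudo-Anosov map of this surface with the same dilatation, whose mapping torus covers $M_j$ with degree $d$. By the closed case,
\begin{equation*}
d\Vol(M_j)\leq\pi d\,|\chi(O_j)|\log\lambda(\psi)\leq\pi d\,|\chi|\log\lambda(\psi)\ .
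\end{equation*}
Dividing by $d$ and letting $j$ tend to infinity completes the proof.
\end{proof}

\begin{thebibliography}{BBB23}

\bibitem[AST07]{AST07} I.~Agol, P.~Storm, W.~Thurston, Lower bounds on volumes of hyperbolic Haken $3$-manifolds, {\it J. Amer. Math. Soc.} {\bf 20} (2007).

\bibitem[AW62]{AW62} L.~Ahlfors, G.~Weill, A uniqueness theorem for Beltrami equations, {\it Proc. Amer. Math. Soc.} {\bf 13} (1962).

\bibitem[Ber70]{Ber70} L.~Bers, On boundaries of Teichm\"uller spaces and on Kleinian groups I, {\it Ann. of Math.} {\bf 91} (1970).

\bibitem[BBB19]{BBB19} M.~Bridgeman, J.~Brock, K.~Bromberg, Schwarzian derivatives, projective structures, and the Weil--Petersson gradient flow for renormalized volume, {\it Duke Math. J.} {\bf 168} (2019).

\bibitem[BBB23]{BBB23} M.~Bridgeman, J.~Brock, K.~Bromberg, The Weil--Petersson gradient flow of renormalized volume and $3$-dimensional convex cores, {\it Geom. Topol.} {\bf 27} (2023).

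\bibitem[BBV23]{BBV23} M.~Bridgeman, K.~Bromberg, F.~Vargas Pallete, Convergence of the gradient flow of renormalized volume to convex cores with totally geodesic boundary, {\it Compos. Math.} {\bf 159} (2023).

\bibitem[Bro03]{Bro03} J.~Brock, Weil--Petersson translation distance and volumes of mapping tori, {\it Comm. Anal. Geom.} {\bf 11} (2003).

\bibitem[BB16]{BB16} J.~Brock, K.~Bromberg, Inflexibility, Weil--Petersson distance, and volumes of fibered $3$-manifolds, {\it Math. Res. Lett.} {\bf 23} (2016).

\bibitem[BS23]{BS23} S.~Bronstein, G.~A.~Smith, On a convexity property of the space of almost fuchsian immersions, arXiv:2301.00715.

\bibitem[CR75]{CR75} M.~Crandall, P.~Rabinowitz, Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems, {\it Arch. Rational Mech. Anal.} {\bf 58} (1975).

\bibitem[DW03]{DW03} G.~Daskalopoulos, R.~Wentworth, Classification of Weil--Petersson isometries, {\it Amer. J. Math.} {\bf 125} (2003).

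\bibitem[Eke74]{Eke74} I.~Ekeland, On the variational principle, {\it J. Math. Anal. Appl.} {\bf 47} (1974).

\bibitem[HPS01]{HPS01} M.~Heusener, J.~Porti, E.~Su\'arez, Regenerating singular hyperbolic structures from Sol, {\it J. Differential Geom.} {\bf 59} (2001).

\bibitem[KKT09]{KKT09} E.~Kin, S.~Kojima, M.~Takasawa, Entropy versus volume for pseudo-Anosovs, {\it Experiment. Math.} {\bf 18} (2009).

\bibitem[KL08]{KL08} B.~Kleiner, J.~Lott, Notes on Perelman's papers, {\it Geom. Topol.} {\bf 12} (2008).

\bibitem[KM18]{KM18} S.~Kojima, G.~McShane, Normalized entropy versus volume for pseudo-Anosovs, {\it Geom. Topol.} {\bf 22} (2018).

\bibitem[Kra72]{Kra72} I.~Kra, {\it Automorphic forms and Kleinian groups}, Benjamin, 1972.

\bibitem[KS08]{KS08} K.~Krasnov, J.-M.~Schlenker, On the renormalized volume of hyperbolic $3$-manifolds, {\it Comm. Math. Phys.} {\bf 279} (2008).

\bibitem[Mas76]{Mas76} H.~Masur, The extension of the Weil--Petersson metric to the boundary of Teichm\"uller space, {\it Duke Math. J.} {\bf 43} (1976).

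\bibitem[Sch13]{Sch13} J.-M.~Schlenker, The renormalized volume and the volume of the convex core of quasifuchsian manifolds, {\it Math. Res. Lett.} {\bf 20} (2013).

\bibitem[Uhl83]{Uhl83} K.~Uhlenbeck, Closed minimal surfaces in hyperbolic $3$-manifolds, in {\it Seminar on minimal submanifolds}, Ann. of Math. Stud. {\bf 103}, 1983.

\bibitem[Wol03]{Wol03} S.~Wolpert, Geometry of the Weil--Petersson completion of Teichm\"uller space, {\it Surv. Differ. Geom.} {\bf 8} (2003).

\end{thebibliography}
\end{document}
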